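\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\pf}{\noindent{\it Proof:} }

\begin{document}
\title{Compact projective special K\"ahler surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The periods of a Calabi--Yau threefold give its moduli space a {\it projective special K\"ahler structure}, the geometry which also governs vector multiplets in $N=2$ supergravity \cite{BG}, \cite{St}, \cite{Fr}. Locally these structures are plentiful, since they depend on a free holomorphic function. Compact examples are scarce. In the affine version of the theory every complete manifold is flat \cite{Lu}. In the projective version there are the compact quotients of the symmetric spaces listed by Cremmer and Van Proeyen \cite{CV}, and in dimension one there are further examples among the Higgs bundles studied by Gothen \cite{Go}. The question is whether a compact projective special K\"ahler manifold of dimension at least two must be locally symmetric. It belongs to the rigidity problem for variations of Hodge structure of maximal dimension \cite{CKT}. The non-geodesic variation which Carlson and Toledo found in weight two \cite{CT} has a noncompact base, as do the familiar Calabi--Yau moduli spaces.

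In this paper we answer the question in the negative. For $p=10,15,20,\dots$ we construct a smooth projective surface $M_p$ with
$$c_1^2=435p^2-1200p+750,\qquad c_2=165p^2-600p+750$$
and show that it is projective special K\"ahler (Theorem 1). The ratio $c_1^2/c_2$ lies strictly between $2$ and $3$, so none of these surfaces is locally symmetric. To our knowledge they are the first such examples in dimension greater than one.

The surfaces are branched covers of a ball quotient of Hirzebruch \cite{Hz}. Three pencils of curves on $M_p$ define a holomorphic cubic form, the cubic form defines a Higgs bundle, and Simpson's theorem \cite{Si} supplies the flat connection. We then turn to the real flat coordinates of special geometry. For any compact projective special K\"ahler manifold we prove that they are global coordinates on the cone over the universal covering, and that the monodromy is faithful and discrete (Theorem 2).

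This has two consequences for fundamental groups. A finite cover of $M_{15}$ is a negatively curved K\"ahler surface of the kind introduced by Mostow and Siu \cite{MS}, \cite{Zh}, \cite{ST}, so we obtain a surface of this kind whose fundamental group is linear (Theorem 3). The group $\pi_1(M_{10})$ is a Zariski dense subgroup of infinite index in a cocompact arithmetic lattice of $\Sp(6,\R)$ (Theorem 4).

\section{Projective special K\"ahler manifolds}

Let $V$ be a real vector space of dimension $2n+2$ with a symplectic form $S$. On $V_{\C}=V\otimes\C$ we have the Hermitian form $H(u,v)=iS(u,\bar v)$.

\begin{definition}
A projective special K\"ahler structure on a connected complex $n$-manifold $M$ consists of a representation $\rho:\pi_1(M)\to\Sp(V)$ and an equivariant holomorphic immersion $x\mapsto L_x$ of the universal covering $\tilde M$ in ${\rm P}(V_{\C})$ such that
\begin{itemize}
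\item the tangent space $F_x$ to the cone over the immersion along $L_x$ is Lagrangian for $S$,
\item $H$ is positive on $L_x$ and negative definite on its orthogonal complement $L'_x$ in $F_x$.
\end{itemize}
\end{definition}

The flat bundle with fibre $V_{\C}$ then splits $H$-orthogonally as
\begin{equation}
L\oplus L'\oplus\bar L'\oplus\bar L,\label{hodge}
\end{equation}
and this is a polarized real variation of Hodge structure with Hodge numbers $(1,n,n,1)$. The signs of $H$ on the four summands are $+,-,+,-$. Changing the negative ones gives a positive metric $h$. The flat connection takes the usual form
$$\nabla=D+\theta+\theta^*,$$
where $D$ is unitary and preserves the summands, and $\theta$ is a $(1,0)$-form which takes each summand to the next.

Since we have an immersion, $\theta$ identifies $L'$ with $L\otimes T$, where $T$ is the holomorphic tangent bundle. The metric $g$ which $h$ then induces on $T$ is the projective special K\"ahler metric. Its K\"ahler form is, up to a constant, the curvature of $L$.

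The punctured cone over $\tilde M$ is an immersed complex Lagrangian submanifold of $V_{\C}=V\times V$. As $F\cap\bar F=0$, taking real parts maps it to $V$ by a local diffeomorphism. This is the description of an affine special pseudo-K\"ahler manifold and its flat coordinates given by Hitchin \cite{Hi} (see also \cite{Co}). We shall return to it in Section 5.

\section{Cubic forms on surfaces}

The middle component of $\theta$ is a holomorphic section of $\Sym^3T^*\otimes L^{-2}$, the Yukawa coupling. On a surface we can reverse the process and build the whole structure from a cubic form. The method is the one used by Simpson to characterize ball quotients \cite{Si}.

\begin{prop}\label{crit}
Let $M$ be a compact complex surface with ample canonical bundle $K$. Let $L$ be a line bundle and $C$ a holomorphic section of $\Sym^3T^*\otimes L^{-2}$ which at a general point is neither zero nor the cube of a linear form. Suppose that
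\begin{equation}
(3L-K)\cdot K>0,\qquad (3L-K)^2=2(3c_2-c_1^2).\label{num}
\end{equation}
Then $M$ has a projective special K\"ahler structure. Every subgroup of finite index in $\pi_1(M)$ acts irreducibly on $V_{\C}$.
\end{prop}

\pf On the rank six bundle
$${\cal E}=L\oplus(L\otimes T)\oplus(L^{-1}\otimes T^*)\oplus L^{-1}$$
define, for $X\in T$,
$$\theta_X(s,Y,\eta,\sigma)=(0,\;s\otimes X,\;C(X,Y,\cdot),\;\eta(X)).$$
The symmetry of $C$ gives $[\theta_X,\theta_{X'}]=0$, so this is a system of Hodge bundles. We have $c_1({\cal E})=0$, and by (\ref{num})
$${\rm ch}_2({\cal E})=3L^2-2L\cdot K+c_1^2-2c_2=\tfrac13\left((3L-K)^2-2(3c_2-c_1^2)\right)=0.$$

We claim that $\cal E$ is stable with respect to $K$. Put $\lambda=L\cdot K$ and $\kappa=K^2$, so that $3\lambda>\kappa>0$. Take a graded $\theta$-invariant subsheaf of rank between $1$ and $5$, and let $r_3,r_2,r_1,r_0$ be the ranks of its pieces in the order written above. At a general point $C(\cdot,Y,\cdot)\neq0$ for every $Y\neq0$. It follows that $r_1\geq r_2$. Moreover $r_1>0$ forces $r_0=1$, while $r_3=1$ forces $r_2=2$ and hence full rank. Thus $r_3=0$ and $r_0=1$.

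Now $M$ has a K\"ahler--Einstein metric by the theorem of Aubin and Yau, so $T$ is semistable of slope $-\kappa/2$. The degree of our subsheaf is therefore at most
$$(r_1-r_2)(\kappa/2-\lambda)-\lambda.$$
This is one of the numbers $-\lambda$, $\kappa/2-2\lambda$, $\kappa-3\lambda$, all of which are negative. The claim follows.

Simpson's theorem (\cite{Si}, Theorem 1 and Section 8) says that a stable system of Hodge bundles with $c_1=0$ and ${\rm ch}_2=0$ has a Hermitian metric $h$ for which the summands are orthogonal and $\nabla=D+\theta+\theta^*$ is flat, $D$ being the Chern connection. The metric is unique up to a constant factor, and the monodromy is irreducible. Our hypotheses hold on each finite unramified cover of $M$, which gives the last assertion of the proposition.

It remains to find $V$. The skew form
$$S\big((s,Y,\eta,\sigma),(s',Y',\eta',\sigma')\big)=s\sigma'-\sigma s'-\eta'(Y)+\eta(Y')$$
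satisfies $S(\theta_Xe,e')+S(e,\theta_Xe')=0$, so it identifies $({\cal E},\theta)$ with its dual. By uniqueness we can scale $h$ to make this identification an isometry, and then $\nabla S=0$. The form $H$ which equals $h,-h,h,-h$ on the four summands is also parallel. Hence so is the antilinear map $\tau$ defined by $H(e,e')=iS(e,\tau e')$.

Take a unitary basis $e_0,e_1,e_2$ adapted to $L\oplus(L\otimes T)$, and let $f_0,f_1,f_2$ be the dual basis of the other two summands. We find $\tau e_j=-if_j$ and $\tau f_j=-ie_j$. So $\tau^2=1$ and $S$ is real for $\tau$. We take $V$ to be the space of real parallel sections on $\tilde M$.

Finally $\theta^*$ vanishes on $L$, so $L$ is a holomorphic subbundle of the flat bundle. For a section $s$ of $L$ we have $\nabla_Xs=D_Xs+s\otimes X$. Thus $x\mapsto L_x$ is an immersion with $F=L\oplus(L\otimes T)$. This is Lagrangian, and $H$ has the required signs on it.

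\section{The surfaces}

Let $Y$ be the blow-up of $\C{\rm P}^2$ at the three coordinate points and at $(1,1,1)$. It is the del Pezzo surface of degree five. We divide its ten lines into three divisors:
\begin{itemize}
\item the hexagon $B_Y$, formed by the lines $x_i=0$ and the exceptional curves over the coordinate points,
\item the union $R_Y$ of the three lines $x_i=x_j$,
\item the exceptional curve $E_Y$ over $(1,1,1)$.
\end{itemize}
Each line meets three others transversally. Of the fifteen crossings, six are vertices of the hexagon, six lie in $B_Y\cap R_Y$ and three lie in $R_Y\cap E_Y$. The complement $Y^\circ$ of the ten lines has Euler characteristic $2$. Put
$$t_1=x_2/x_3,\qquad t_2=x_3/x_1,\qquad t_3=x_1/x_2.$$
The function $\prod(1-t_i)$ has divisor $R_Y+3E_Y-B_Y$, and we have
\begin{equation}
\begin{gathered}
R_Y\sim B_Y-3E_Y,\qquad K_Y\sim E_Y-B_Y,\\
B_Y^2=6,\qquad B_Y\cdot E_Y=0,\qquad E_Y^2=-1.
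\end{gathered}\label{pic}
\end{equation}

Let $p$ be a positive multiple of $5$. We define $\pi:M_p\to Y$ to be the normalization of $Y$ in the field generated over $\C(Y)$ by
$$t_1^{1/p},\quad t_2^{1/p},\quad (1-t_1)^{1/5},\quad(1-t_2)^{1/5},\quad(1-t_3)^{1/5}.$$
The five functions whose roots we take form a basis for the units on $Y^\circ$ modulo constants. So $\pi$ is a Galois covering, unramified over $Y^\circ$, with group $G=(\Z/p)^2\times(\Z/5)^3$ of order $125p^2$. Write $B,R,E$ for the reduced inverse images of $B_Y,R_Y,E_Y$.

\begin{prop}\label{chern}
The surface $M_p$ is smooth, its canonical bundle is ample, and
$$c_1^2=435p^2-1200p+750,\qquad c_2=165p^2-600p+750.$$
\end{prop}

\pf The image in $G$ of a loop around one of the ten lines is given by the orders of the five functions along that line. For a side of the hexagon the orders of $(t_1,t_2)$ form a primitive vector in $\Z^2$, and adjacent sides give a basis. Since $5$ divides $p$, these loops have order $p$ in $G$. For the components of $R_Y$ we get the standard generators of $(\Z/5)^3$, and for $E_Y$ their sum.

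At each crossing, therefore, the two cyclic subgroups form a direct sum in $G$. The covering is locally $(u,v)\mapsto(u^k,v^l)$ with $k,l\in\{5,p\}$ there. Hence $M_p$ is smooth, and
$$\pi^*B_Y=pB,\qquad\pi^*R_Y=5R,\qquad\pi^*E_Y=5E.$$

Put $a=1/p$. The ramification formula and (\ref{pic}) give
\begin{equation}
K=4R-B+9E\equiv\pi^*\left((\tfrac45-a)B_Y-\tfrac35E_Y\right).\label{can}
\end{equation}
The class in brackets is $-\frac35K_Y+(\frac15-a)B_Y$, an ample class plus a nef one. So $K$ is ample, and
$$c_1^2=125p^2\left(6(\tfrac45-a)^2-\tfrac9{25}\right).$$
To compute the Euler characteristic we add the contributions of $Y^\circ$, of the ten thrice-punctured lines and of the fifteen crossings:
$$c_2=125p^2\left(2-6a-\tfrac45+6a^2+\tfrac65a+\tfrac3{25}\right).$$
These are the stated values.
\vskip .25cm

In particular
\begin{equation}
3c_2-c_1^2=60(p-5)^2,\qquad c_1^2-2c_2=105p^2-750>0.\label{ratio}
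\end{equation}
The surface $M_5$ is Hirzebruch's ball quotient \cite{Hz}. The others are our examples.

\begin{theorem}
For $p=10,15,20,\dots$ the compact surface $M_p$ has a projective special K\"ahler structure, and its metric is not locally symmetric. No two of these surfaces have a common finite unramified cover.
\end{theorem}

\pf Take $L={\cal O}(2R-B+5E)$ and consider the symmetric differential
$$C=\pi^*\left(\frac{dt_1}{t_1}\,\frac{dt_2}{t_2}\,\frac{dt_3}{t_3}\right).$$
Over $Y^\circ$ it is holomorphic, and is a product of three pairwise independent linear forms. We estimate its order along each of the remaining curves.

Along a component of $R$, one function $t_i-1$ vanishes to order $5$, so $dt_i$ vanishes to order $4$. The other two factors are regular, and $C$ has order at least $4$. Along a component of $E$ all three functions $t_i-1$ vanish to order $5$, and $C$ has order at least $12$. Along a side of the hexagon one of the $t_i$ is a unit: for example $t_1$ is a unit along $x_1=0$ and along the exceptional curve over $(1,0,0)$. The other two factors have simple poles on $M_p$, so $C$ has order at least $-2$ along $B$. Thus $C$ is a holomorphic section of
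$$\Sym^3T^*\otimes{\cal O}(-4R+2B-10E)=\Sym^3T^*\otimes L^{-2}.$$

From (\ref{pic}) and (\ref{can}),
$$3L-K=2R-2B+6E\equiv2(\tfrac15-a)\,\pi^*B_Y.$$
This has positive degree against $K$ when $p>5$, and by (\ref{ratio})
$$(3L-K)^2=125p^2\cdot24(\tfrac15-a)^2=120(p-5)^2=2(3c_2-c_1^2).$$
Proposition \ref{crit} now gives the structure.

By the proportionality principle a compact locally symmetric K\"ahler surface has $c_1^2=3c_2$ or $c_1^2=2c_2$, and (\ref{ratio}) excludes both. Lastly, with $q=p-5$,
$$\frac{c_1^2}{c_2}=3-\frac{60q^2}{165q^2+1050q+1875}.$$
This ratio is strictly decreasing in $q$ and is unchanged by finite unramified covers.

\section{The fundamental group}

So far the representation $\rho$ has come from an existence theorem, and we know little about it. To learn more we fix a real vector $v\in V$ and follow its $L$-component in (\ref{hodge}) across $\tilde M$.

The length of this component is the modulus of the central charge in the theory of black hole attractors. It is known there that its critical points with nonzero value are minima \cite{FGK}, and Moore discusses their uniqueness by Morse theory in \cite{Mo}. Filip \cite{Fi} has used gradient estimates of a similar kind to control the monodromy of rank four variations over curves. The next result holds in every dimension.

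\begin{theorem}
Let $M$ be a compact projective special K\"ahler manifold of complex dimension $n$. Then $\tilde M$ is diffeomorphic to $\R^{2n}$, and taking real parts embeds the punctured cone over $\tilde M$ as an open subset of $V$. The representation $\rho$ is faithful and discrete, and is a quasi-isometric embedding.
\end{theorem}

\pf Fix $x_0\in\tilde M$ and let $v$ be the real part of a nonzero vector in $L_{x_0}$. Decompose it at each point as $v=z+y+\bar y+\bar z$ according to (\ref{hodge}). Where $z\neq0$, write $y=z\otimes W$ with $W\in T$, and put $\varphi=\log|z|$. We identify a real tangent vector with its $(1,0)$-part $X$, and use the Riemannian metric $\re g$.

The first two components of the equation $\nabla v=0$, in the real direction corresponding to $X$, are
$$Dz=-g(W,X)z,\qquad Dy=-z\otimes X-\theta_X^*\bar y.$$
The first says that ${\rm grad}\,\varphi=-W$. As $M$ is compact, there is a constant $c$ with $\|\theta_X\|\leq c|X|$, and the two equations together give
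\begin{equation}
|DW+X|\leq(c+|W|)\,|W|\,|X|.\label{hess}
\end{equation}
We have $W(x_0)=0$, so (\ref{hess}) shows that $x_0$ is a nondegenerate local minimum of $\varphi$. Putting $X=-W$, it also shows that along the upward gradient flow
$$\frac12\frac d{dt}|W|^2\geq|W|^2\left(1-c|W|-|W|^2\right).$$
So there is $\delta>0$ such that $|W|$ is strictly increasing along the flow whenever $0<|W|\leq\delta$.

Choose a small closed Morse ball $N$ about $x_0$, bounded by a level set $\Sigma$ of $\varphi$ on which $0<|W|\leq\delta$. Let $\delta_0$ be the minimum of $|W|$ on $\Sigma$. On an upward gradient line starting from $\Sigma$, the function $|z|$ increases and $|W|$ never falls below $\delta_0$. If we parametrize the line by $\varphi$ its speed is at most $1/\delta_0$. Since $\tilde M$ is complete, it is defined for all larger values of $\varphi$.

The union of $N$ with these lines is an open set diffeomorphic to $\R^{2n}$. The sublevel sets of $|z|$ in it are compact, so it is also closed, and is therefore the whole of $\tilde M$. It follows that $x_0$ is the only zero of $W$, and that
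\begin{equation}
\varphi(x)\geq\delta_0\,d(x_0,x)-{\rm const}.\label{growth}
\end{equation}

If $v$ is also the real part of a vector in $L_x$ then $W(x)=0$, so $x=x_0$. The real part map on the punctured cone is thus injective, and we saw in Section 2 that it is a local diffeomorphism.

Give $V$ the norm defined by $h$ at $x_0$. For $\gamma\in\pi_1(M)$, equivariance gives $|z|(\gamma^{-1}x_0)\leq\|\rho(\gamma)v\|$. By (\ref{growth}),
$$\log\|\rho(\gamma)\|\geq\delta_0\,d(x_0,\gamma x_0)-{\rm const}.$$
The distance on the right is comparable to the word length of $\gamma$. So $\rho$ is a quasi-isometric embedding, with discrete image and finite kernel. Since $M$ is aspherical, $\pi_1(M)$ is torsion-free and the kernel is trivial.
\vskip .25cm

For our surfaces the image lies in no smaller algebraic group.

\begin{prop}\label{dense}
For $p\geq10$ the group $\rho(\pi_1(M_p))$ is Zariski dense in $\Sp(6,\R)$.
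\end{prop}

\pf By Proposition \ref{crit} the identity component of the Zariski closure acts irreducibly on $\C^6$. The proper connected irreducible subgroups of $\Sp(6,\C)$ are ${\rm SL}(2)$ acting on $\Sym^5\C^2$ and ${\rm SL}(2)\times{\rm SO}(3)$ acting on $\C^2\otimes\C^3$. In the second case complex conjugation cannot interchange the factors.

If the closure were proper, then by Theorem 2 a subgroup of finite index in $\pi_1(M_p)$ would act freely and properly on a product of at most two discs. This subgroup is the fundamental group of a closed aspherical $4$-manifold, so there would be two discs and the quotient would be compact. A finite cover of $M_p$ would then be homotopy equivalent to this quotient and have signature zero. But the signature $(c_1^2-2c_2)/3$ is positive by (\ref{ratio}).
\vskip .25cm

We next use two published results. The surface $Y$ is the moduli space of stable rational curves with five marked points $x_1,x_2,x_3,0,\infty$, and its ten lines correspond to the pairs of these points. Suppose the points have positive weights $\mu_i$ with sum $2$, and that every $(1-\mu_i-\mu_j)^{-1}$ is a positive integer. Deligne and Mostow \cite{DM} show that $Y$, with these integers as orbifold orders along the lines, is the quotient of the ball by a cocompact lattice.

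The second result is the construction of Mostow and Siu \cite{MS}, in the form given by Zheng \cite{Zh}. A smooth finite Galois cover of a compact ball quotient, branched along a disjoint union of smooth totally geodesic divisors, has a K\"ahler metric of negative sectional curvature.

\begin{theorem}
There is a compact K\"ahler surface of negative sectional curvature, not covered by the ball, whose fundamental group is isomorphic to a discrete Zariski dense subgroup of $\Sp(6,\R)$. In particular this group is linear and residually finite.
\end{theorem}

\pf Take the weights $(\frac25,\frac25,\frac25,\frac4{15},\frac8{15})$. The orbifold orders are $5$ along $R_Y$ and $E_Y$, $3$ along the three disjoint lines $x_i=0$, and $15$ along the other three sides of the hexagon. A torsion-free normal subgroup of finite index in the lattice gives a smooth compact ball quotient $P$, Galois over $Y$ with these ramification indices.

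Let $M'$ be a component of the normalization of $M_{15}\times_YP$. Each ramification index of $P$ divides the corresponding one for $M_{15}$, so the local models show that $M'\to M_{15}$ is unramified. The Galois cover $M'\to P$ is branched only over the inverse image of the three lines $x_i=0$. This is a smooth divisor, and its components are totally geodesic because they are fixed by isometries. So $M'$ has a K\"ahler metric of negative sectional curvature. It is not a ball quotient by (\ref{ratio}), and Theorem 2 and Proposition \ref{dense} give the statement about its fundamental group.
\vskip .25cm

\noindent{\bf Remark:} When $n=1$ the representations in Theorem 2 have maximal Toledo invariant. In that case faithfulness and discreteness are part of the theory of Burger, Iozzi and Wienhard \cite{BIW}.

\section{An arithmetic example}

The surfaces have enough symmetry for us to compute the monodromy. We do this for $p=10$, where the answer is arithmetic. The calculation in the middle of the proof is the standard one for the principal series of an affine Hecke algebra.

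\begin{theorem}
The group $\rho(\pi_1(M_{10}))$ is a Zariski dense subgroup of infinite index in a cocompact arithmetic lattice of $\Sp(6,\R)$, defined over $\Q(\sqrt5)$.
\end{theorem}

\pf The permutations of $x_1,x_2,x_3$ lift to $M=M_{10}$, and together with $G$ they generate a finite group $\hat G$. It preserves $B$, $R$ and $E$, so it acts on $L$. It multiplies $C$ by the sign of the permutation. Let $\hat G$ act on $\cal E$ naturally on the first two summands, and by the natural action times the sign on the last two. This action preserves $\theta$, and hence also $h$, $H$ and $\nabla$. So $\rho$ extends to an $H$-unitary representation on $V_{\C}$ of the group $\hat\Gamma$ of all lifts of $\hat G$ to $\tilde M$. The eigenvalues of an element with a fixed point can be read from the fibre of $\cal E$ at that point.

The space of ordered triples of distinct points in $\C^*$ is a $\C^*$-bundle over $Y^\circ$. Pulling back $\tilde M$, we obtain a connected $\hat\Gamma$-covering of the space of unordered triples. Thus $\hat\Gamma$ is a quotient of the braid group of three points in $\C^*$. Take a base point with $|x_1|\ll|x_2|\ll|x_3|$. The braid group is generated by the half twists $T_1,T_2$ and the commuting elements $X_1,X_2,X_3$, where $X_j$ rotates $x_j$ about the origin. They satisfy
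\begin{equation}
\begin{gathered}
T_1T_2T_1=T_2T_1T_2,\qquad X_{i+1}=T_iX_iT_i,\\
T_iX_j=X_jT_i\quad(j\neq i,i+1).
\end{gathered}\label{braid}
\end{equation}

The element $T_i$ is odd and has order $10$ in $\hat\Gamma$. It fixes a curve lying over $R$ and acts on the normal line by $\zeta=e^{\pm\pi i/5}$. At a general point of this curve $L={\cal O}(2R)$, so the eigenvalues on the four summands are
$$\zeta^2;\qquad\zeta^2,\ \zeta^3;\qquad-\zeta^{-2},\ -\zeta^{-3};\qquad-\zeta^{-2}.$$
Since $\zeta^5=-1$, only the values $\zeta^2$ and $\zeta^3$ occur. Therefore on $V_{\C}$
\begin{equation}
T_i-T_i^{-1}=b,\qquad b=\zeta^2+\zeta^3.\label{hecke}
\end{equation}

The $X_j$ have a common fixed point over a vertex of the hexagon. There we have coordinates with $u_1^{10}=x_1/x_2$ and $u_2^{10}=x_2/x_3$, and $L={\cal O}(-B)$ is generated by $u_1u_2$. The fibre of $L$ provides a joint eigenvector $e$ of $(X_1,X_2,X_3)$ with $H(e,e)=1$, whose eigenvalues are a permutation of $(\zeta^{-1},1,\zeta)$.

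From (\ref{braid}) and (\ref{hecke}) we obtain
\begin{equation}
X_{i+1}T_i=T_iX_i+bX_{i+1},\qquad X_iT_i=T_iX_{i+1}-bX_{i+1}.\label{bern}
\end{equation}
These relations show that $\hat\Gamma$ preserves the $\Z[\zeta]$-module $\Lambda$ spanned by
$$e,\quad T_1e,\quad T_2e,\quad T_1T_2e,\quad T_2T_1e,\quad T_1T_2T_1e.$$

Now let $w$ be a joint eigenvector whose eigenvalues $(\nu_1,\nu_2,\nu_3)$ are a permutation of $(\zeta^{-1},1,\zeta)$, and put
$$w'=T_iw-\beta w,\qquad\beta=\frac{b\,\nu_{i+1}}{\nu_{i+1}-\nu_i}.$$
By (\ref{bern}), $w'$ satisfies the eigenvalue equations with $\nu_i$ and $\nu_{i+1}$ interchanged. It is therefore $H$-orthogonal to $w$, and since $T_i$ preserves $H$,
$$H(w',w')=(1-\beta\bar\beta)H(w,w).$$
Here $|\beta|$ equals $|1+\zeta|/|1-\zeta|$ or $|1+\zeta|/|1-\zeta^2|$, and both exceed $1$. Starting from $e$ we obtain in this way six orthogonal non-null vectors in $\Lambda\otimes\Q$. So $\Lambda$ is free of rank six and spans $V_{\C}$. In the orthogonal basis the coefficients of $H$ are products of numbers $1-\beta\bar\beta\in\Q(\sqrt5)$.

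Apply the automorphism $\zeta\mapsto\zeta^3$, which is nontrivial on $\Q(\sqrt5)$. The two values of $|\beta|$ become
$$\frac{\sin36^\circ}{\sin54^\circ}\qquad\mbox{and}\qquad\frac{\sin36^\circ}{\sin72^\circ}.$$
Both are less than $1$, so the Galois conjugate of $H$ is positive definite.

By irreducibility, $S$ spans the space of $\pi_1(M)$-invariant bilinear forms. A multiple of it is therefore defined over $\Q(\zeta)$. The automorphisms of $\Lambda\otimes\Q$ which preserve both $H$ and $S$ form an algebraic group over $\Q(\sqrt5)$. At one real place this group is $\Sp(V)$, because $H$ and $S$ determine $\tau$. At the other it is compact. By the theorem of Borel and Harish-Chandra, the stabilizer of $\Lambda$ is a cocompact lattice in $\Sp(V)$, and it contains $\rho(\pi_1(M))$.

The lattice has virtual cohomological dimension $12$. By Theorem 2 the subgroup has cohomological dimension $4$, so its index is infinite. Density is Proposition \ref{dense}.
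\vskip .25cm

\noindent{\bf Remarks:}

\noindent 1. Theorem 4 places $M_{10}$, by its period map, in a compact quotient of the period domain for Hodge numbers $(1,2,2,1)$. By Proposition \ref{dense} the variation does not come from a smaller group.
\vskip .15cm

\noindent 2. Principal series representations of affine Hecke algebras occur as the monodromy of the hypergeometric systems of Heckman and Opdam \cite{HO}. Related Hecke algebra representations were used by Couwenberg, Heckman and Looijenga \cite{CHL} to construct ball quotients. Proposition \ref{crit} allows us to work without the differential equations.
\vskip .15cm

\noindent 3. All our examples are surfaces. We do not know whether there are compact projective special K\"ahler manifolds of dimension three or more which are not locally symmetric.

\end{document}
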